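\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollarystar}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aconv}{aconv}
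\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The finite-dimensional complemented subspaces theorem]%
{The complemented subspaces theorem in finite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An infinite-dimensional Banach space whose subspaces are all
$\lambda$-complemented is within distance $4\lambda^2$ of a Hilbert
space. The proof needs room for a large Euclidean subspace, and the
known finite-dimensional estimates involve higher powers of~$\lambda$.

We show that the quadratic estimate holds in every finite dimension,
with the same leading constant: the distance is at most
$4\lambda^2+C\lambda\log(2\lambda)$.

We also determine the dependence on the dimension. For
$\log^3(en)\le\lambda\le\sqrt n$, the largest possible distance in
dimension at most $n$ has order $\lambda\log(en/\lambda^2)$. In
particular, the largest relative projection constant of a subspace
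determines the distance to Euclidean space up to a factor $\log n$, and
this factor is optimal. The results hold for real and complex scalars.
\end{abstract}

\maketitle

\section{Introduction}

Lindenstrauss and Tzafriri \cite{LT} showed that a Banach space in
which every closed subspace is complemented is isomorphic to a Hilbert
space. Their theorem compares two numbers: the Banach--Mazur distance
$d_X$ from $X$ to a Hilbert space, and the supremum $\Lambda(X)$ of the
relative projection constants of the finite-dimensional subspaces of
$X$. Orthogonal projections give $\Lambda(X)\le d_X$. Conversely, the
refinements of Kadets--Mityagin \cite{KM} and Figiel (see
\cite{AK,Kalton}) give
\begin{equation}\label{eq:classical}
d_X\le 4\Lambda(X)^2\qquad\text{if }\dim X=\infty.
\end{equation}

The proof of \eqref{eq:classical} places a Euclidean space of dimension
$\dim E$ next to a given subspace $E\subset X$, and then projects onto
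the graph of an isomorphism between the two. If $X$ is
finite-dimensional and $E=X$, there is no room to do this. A
finite-dimensional version was nevertheless obtained by Figiel,
Lindenstrauss and Milman \cite{FLM}, with the bound
$C\Lambda(X)^{32}$. Tomczak-Jaegermann \cite{TJ} lowered the exponent
to $5$, and the best estimate known to us is Kalton's \cite{Kalton},
of order $\Lambda(X)^4$ up to logarithmic
factors.\footnote{These three exponents are quoted from memory, for
comparison only. None of them is used below.}
This leaves the problem of whether the quadratic estimate holds in
finite dimensions. We prove that it does.

\begin{theoremA}
There is an absolute constant $C$ such that every finite-dimensional
normed space $X$ satisfies
\[
d_X\le 4\Lambda(X)^2+C\Lambda(X)\log\bigl(2\Lambda(X)\bigr).
\]
\end{theoremA}

The proof starts from Ader's description of distance ellipsoids
\cite{Ader}, extended to all dimensions by Grundbacher and Kobos
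\cite{GK}: the two sets of contact points carry probability measures
with a common second moment. We show that the $k$-th eigenvalue of this
operator is at most $C\Lambda(X)/(k\,d_X)$ (Lemma~\ref{lem:decay}). It
follows that a relatively small random set of contact points spans a
subspace $E$ with $d_E$ close to $d_X$. For such an $E$ the graph
argument is available.

The second result takes the dimension into account. Put
\[
\Delta(n,\lambda):=\sup\{d_X:\dim X\le n,\ \Lambda(X)\le\lambda\}.
\]
By John's theorem, only the range $1\le\lambda\le\sqrt n$ is of
interest.

\begin{theoremB}
There is an absolute constant $c>0$ such that, for
$1\le\lambda\le\sqrt n$,
\[
c\lambda\min\Bigl\{\lambda^{1/3},\,\log\frac{en}{\lambda^2}\Bigr\}
\le\Delta(n,\lambda)\le 180\,\lambda\log\frac{en}{\lambda^2}.
\]
Thus $\Delta(n,\lambda)$ has order $\lambda\log(en/\lambda^2)$
throughout the range $\log^3(en)\le\lambda\le\sqrt n$.
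\end{theoremB}

\begin{corollarystar}
The supremum of $d_X/\Lambda(X)$ over all spaces of dimension at most
$n$ has order $\log(en)$.
\end{corollarystar}

We do not determine the order of $\Delta(n,\lambda)$ when $\lambda$ is
much smaller than $\log^3 n$.

The upper estimate in Theorem~B is close to two earlier works. Johnson,
K\"onig, Maurey and Retherford \cite{JKMR} linked complemented
subspaces with eigenvalues of nuclear operators. Pisier \cite{Pisier}
characterised weak Hilbert spaces by determinants and bounded their
Euclidean distances logarithmically. Our argument keeps the dependence
on $\Lambda(X)$ linear and covers real scalars, where projections
control only the real parts of eigenvalues. The main part of Theorem~B
is the lower estimate. Its examples have random vertices, in the
tradition of Gluskin \cite{Gluskin}, spread over blocks of
geometrically increasing dimensions. Every block contributes to $d_X$,
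whereas a nuclear operator with coefficients of comparable size
effectively sees only a bounded number of blocks.

\subsection*{Organisation}

All spaces are non-zero and finite-dimensional over $\K=\R$ or
$\K=\C$. The letters $c$ and $C$ denote positive absolute constants
that may change from line to line. Section~\ref{sec:prelim} collects
three preliminary facts, and Section~\ref{sec:det} proves the
eigenvalue estimate. Theorem~A is proved in Section~\ref{sec:A}.
Section~\ref{sec:change} prepares the construction in
Section~\ref{sec:B}, which yields Theorem~B and the corollary.

\section{Preliminaries: projection constants and contact points}
\label{sec:prelim}

Let $X=(\K^n,\|\cdot\|)$. We write $\ip{\cdot}{\cdot}$ for the standard
inner product, linear in the first variable, and $|\cdot|$ for the
Euclidean norm. We put
\[
\|x\|_*:=\sup_{\|z\|\le1}|\ip zx|,\qquad (y\otimes x)z:=\ip zx\,y.
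\]
The \emph{nuclear norm} $\nu$ on the operators on $X$ has unit ball
$\conv\{y\otimes x:\|y\|\le1,\ \|x\|_*\le1\}$, and is in trace duality
with the operator norm. The Schatten norms for the Euclidean structure
are denoted by $\sigma_p$, $1\le p\le\infty$. For a subspace
$F\subset X$, let $\lambda(F,X)$ be the least norm of a projection of
$X$ onto $F$, so that $\Lambda(X)=\sup_F\lambda(F,X)$. Neither
$\Lambda(X)$ nor $d_X$ increases on passing to a subspace.

The first lemma is the standard dual description of minimal
projections; compare \cite[Section~2]{Basso}.

\begin{lemma}\label{lem:duality}
$\Lambda(X)=\sup\{|\tr(T|_F)|:\nu(T)\le1,\ F\subset X,\ T(F)\subset F\}$.
\end{lemma}

\begin{proof}
If $T(F)\subset F$ and $P$ projects onto $F$, then
$|\tr(T|_F)|=|\tr(TP)|\le\nu(T)\|P\|$. Conversely, $\lambda(F,X)$ is
the distance from $P$ to the linear space of operators $R$ with
$R(X)\subset F$ and $R|_F=0$. The Hahn--Banach theorem gives $T$ with
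$\nu(T)\le1$, $\tr(TP)=\lambda(F,X)$ and $\tr(TR)=0$ for all such $R$.
Taking $R=f\otimes x$ with $f\in F$ and $x\perp F$ shows that
$T(F)\subset F$.
\end{proof}

By a \emph{random unit vector} we mean a random vector $y$ taking
finitely many values, all of Euclidean norm one. Its second moment
$\Sigma_y:=\E\,y\otimes y$ is a positive operator of trace one. The
next lemma is due to Ader \cite{Ader} and Grundbacher--Kobos \cite{GK}.
We include the short proof, which applies to both scalar fields.

\begin{lemma}\label{lem:Ader}
Let $d:=d_X$, and choose coordinates so that $|z|\le\|z\|\le d|z|$ for
all $z$. There are random unit vectors $y$ and $x$ with
\[
\|y\|=1,\qquad \|x\|_*=1/d,\qquad \Sigma_y=\Sigma_x.
\]
\end{lemma}

\begin{proof}
Let $C_t:=\{z:|z|=1,\ \|z\|=t\}$. Both $C_1$ and $C_d$ are non-empty,
by the minimality of $d$. Suppose that the compact convex sets
$\conv\{z\otimes z:z\in C_1\}$ and $\conv\{z\otimes z:z\in C_d\}$ are
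disjoint. Their elements have trace one, so there is a self-adjoint
$H$ with $\ip{Hz}z<0$ on $C_1$ and $\ip{Hz}z>0$ on $C_d$. By
compactness, for small $t>0$ the Euclidean norm
$|z|_t:=(|z|^2+t\ip{Hz}z)^{1/2}$ satisfies $1<\|z\|/|z|_t<d$ on the
whole unit sphere. This gives $d_X<d$, a contradiction.

Hence there are $y$ with values in $C_1$ and $x$ with values in $C_d$
such that $\Sigma_y=\Sigma_x$. Given $x\in C_d$, choose $\xi$ with
$\|\xi\|_*=1$ and $\ip x\xi=d$. Since $|\xi|\le d$, equality in the
Cauchy--Schwarz inequality gives $\xi=dx$.
\end{proof}

We also need an approximate converse. It uses the Powers--St{\o}rmer
inequality \cite{PS}: for positive operators $S_1$ and $S_2$,
\begin{equation}\label{eq:PS}
\sigma_2\bigl(S_1^{1/2}-S_2^{1/2}\bigr)^2\le\sigma_1(S_1-S_2).
\end{equation}

\begin{lemma}\label{lem:moments}
Let $y$ and $x$ be random unit vectors with $\|y\|\le1/\alpha$ and
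$\|x\|_*\le1/\beta$, and let $E\subset X$ be the span of the values of
$y$. Then
\[
d_E\ge\alpha\beta\Bigl(1-\tfrac12\sigma_1(\Sigma_y-\Sigma_x)\Bigr).
\]
\end{lemma}

\begin{proof}
Choose a positive definite $S\colon E\to E$ with
$|Sz|\le\|z\|\le d_E|Sz|$ for $z\in E$. Extend both $S$ and $S^{-1}$ by
zero on $E^\perp$. Then $|Sy|\le1/\alpha$ and $|S^{-1}x|\le d_E/\beta$.
The range of $\Sigma_y^{1/2}$ lies in $E$, so
\[
\tr\bigl(\Sigma_x^{1/2}\Sigma_y^{1/2}\bigr)
=\tr\bigl(\Sigma_x^{1/2}S^{-1}\,S\Sigma_y^{1/2}\bigr)
\le\bigl(\E|S^{-1}x|^2\;\E|Sy|^2\bigr)^{1/2}
\le\frac{d_E}{\alpha\beta}.
\]
By \eqref{eq:PS}, the left-hand side is at least
$1-\frac12\sigma_1(\Sigma_y-\Sigma_x)$.
\end{proof}

Finally, if $y_1,\dots,y_m$ are independent copies of a random unit
vector $y$, then
\begin{equation}\label{eq:sampling}
\E\,\sigma_2\Bigl(\frac1m\sum_{i=1}^my_i\otimes y_i-\Sigma_y\Bigr)^2
=\frac{1-\sigma_2(\Sigma_y)^2}{m}\le\frac1m.
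\end{equation}

\section{Determinants and the decay of eigenvalues}\label{sec:det}

\begin{definition}
Let $\rho(X)$ be the maximum of
$|\det(\ip{y_j}{x_i})_{i,j=1}^k|^{1/k}$ over all $1\le k\le\dim X$ and
all vectors with $\|y_j\|\le1$ and $\|x_i\|_*\le1$.
\end{definition}

This is the determinant constant of the theory of weak Hilbert spaces
\cite{Pisier}. Clearly $\rho(X)\ge1$.

\begin{lemma}\label{lem:rho}
$\rho(X)\le64\,\Lambda(X)$.
\end{lemma}

\begin{proof}
Write $\rho:=\rho(X)$ and $\Lambda:=\Lambda(X)$, and let
$G=(\ip{y_j}{x_i})_{i,j=1}^k$ attain the maximum. For
$\varepsilon\in\{-1,1\}^k$, let $w_1,\dots,w_k$ be the complex
eigenvalues of $\rho^{-1}G\diag(\varepsilon)$. Then $\prod_j|w_j|=1$,
and the $w_j$ are the non-zero eigenvalues, with multiplicity, of
\[
T_\varepsilon:=\rho^{-1}\sum_{j=1}^k\varepsilon_j\,y_j\otimes x_j,
\qquad \nu(T_\varepsilon)\le k/\rho.
\]
Apply Lemma~\ref{lem:duality} to the spectral subspaces of
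$T_\varepsilon$ for the open right and left half-planes. These
subspaces are defined over $\R$ as well, because the half-planes are
invariant under conjugation. We obtain
\begin{equation}\label{eq:realparts}
\sum_{j=1}^k|\re w_j|\le 2\Lambda k/\rho.
\end{equation}
If $\K=\C$, the same holds for the imaginary parts. The
arithmetic--geometric mean inequality then gives
$k\le\sum_j|w_j|\le4\Lambda k/\rho$, which finishes the proof in that
case.

Let $\K=\R$. Denoting the principal submatrices of $G$ by $G_J$, put
\[
p_\varepsilon(z):=\prod_{j=1}^k(1+zw_j)
=\sum_{J\subset\{1,\dots,k\}}z^{|J|}\rho^{-|J|}\det G_J
\prod_{j\in J}\varepsilon_j,
\qquad
M_\varepsilon:=\prod_{j=1}^k\max\{1,|w_j|\}.
\]
By Jensen's formula, $\log M_\varepsilon$ is the mean of
$\log|p_\varepsilon|$ over the unit circle. The definition of $\rho$
gives $|p_\varepsilon|\le2^k$ on that circle, so
$M_\varepsilon\le2^k$. For uniformly random signs, orthogonality of the
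Walsh functions shows that $V:=\E|p_\varepsilon(z)|^2\ge1$ has the same
value at all points of the circle. By concavity of the logarithm,
$M_\varepsilon^2$ is at most the mean of $|p_\varepsilon|^2$ over the
circle. Hence
\begin{equation}\label{eq:Mahler}
\E M_\varepsilon^2\le V=\E|p_\varepsilon(\mathrm i)|^2.
\end{equation}

Set $r_j:=\min\{|w_j|,|w_j|^{-1}\}$. Then
$\prod_jr_j=M_\varepsilon^{-2}\ge4^{-k}$, and so
$\sum_jr_j^2\ge k/16$. The identity
$|1+w^2|^2=(1-|w|^2)^2+4(\re w)^2$ gives
\[
|1+w^2|\le\exp\bigl(-|w|^2+2|\re w|\bigr)\qquad(|w|\le1).
\]
For $|w|>1$ we apply this to $1/w$, noting that
$|\re(1/w)|\le|\re w|$. Since $p_\varepsilon$ has real coefficients,
\eqref{eq:realparts} now yields, for every $\varepsilon$,
\[
|p_\varepsilon(\mathrm i)|^2
=|p_\varepsilon(\mathrm i)p_\varepsilon(-\mathrm i)|
=\prod_{j=1}^k|1+w_j^2|
\le M_\varepsilon^2\exp\Bigl(-\frac k{16}+\frac{4\Lambda k}{\rho}\Bigr).
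\]
Taking expectations and using \eqref{eq:Mahler}, we see that the
exponent is non-negative. Thus $\rho\le64\Lambda$.
\end{proof}

Both of our upper estimates rest on the next lemma.

\begin{lemma}\label{lem:decay}
In the setting of Lemma~\ref{lem:Ader}, let $s_1\ge\dots\ge s_n\ge0$ be
the eigenvalues of $\Sigma:=\Sigma_y=\Sigma_x$. Then $\sum_ks_k=1$ and
\[
d_X\,s_k\le\frac ek\min\bigl\{64\Lambda(X),\sqrt k\bigr\}
\qquad(1\le k\le n).
\]
\end{lemma}

\begin{proof}
Take independent copies $y_1,\dots,y_k$ of $y$ and $x_1,\dots,x_k$ of
$x$, and work in an orthonormal eigenbasis of $\Sigma$. For a
$k$-element set $J\subset\{1,\dots,n\}$, let $Y_J$ be the minor of the
matrix $[y_1\cdots y_k]$ with rows in $J$, and define $X_J$ similarly.
Expanding the determinants gives
\[
\E\,Y_J\overline{Y_{J'}}=\E\,X_J\overline{X_{J'}}
=k!\det(\Sigma_{ab})_{a\in J,\,b\in J'}.
\]
This equals $k!\prod_{a\in J}s_a$ when $J=J'$, and vanishes otherwise.
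By the Cauchy--Binet formula,
\[
\E\bigl|\det(\ip{y_j}{x_i})\bigr|^2
=(k!)^2\sum_{|J|=k}\prod_{a\in J}s_a^2
\ge\Bigl(\frac{ks_k}{e}\Bigr)^{2k}.
\]
On the other hand, $\|y_j\|=\|d_Xx_i\|_*=1$. Lemma~\ref{lem:rho} and
Hadamard's inequality therefore give
$d_X|\det(\ip{y_j}{x_i})|^{1/k}\le\min\{64\Lambda(X),\sqrt k\}$.
\end{proof}

\section{Proof of Theorem~A}\label{sec:A}

In this section $n:=\dim X$, $d:=d_X$ and $\Lambda:=\Lambda(X)$, and the
coordinates are those of Lemma~\ref{lem:Ader}. We first check how much
room the classical proof of \eqref{eq:classical} needs. The argument
combines the Gaussian form of Milman's proof of Dvoretzky's theorem
\cite{Milman} with the graph argument of \cite{LT}, in the form given
in \cite{AK}.

\begin{lemma}\label{lem:small}
Let $c_0:=10^{-5}$. If $E\subset X$ and $\dim E\le c_0n/d^5$, then
$d_E\le4\Lambda^2+12\Lambda$.
\end{lemma}

\begin{proof}
\emph{Adding a Euclidean summand.}
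Put $m:=\dim E$. Let $g_1,\dots,g_m$ be independent standard Gaussian
vectors in the real Euclidean space underlying $\K^n$, and let
$M:=\E\|g_1\|\ge\E|g_1|\ge\sqrt n/2$. On $Z:=E\oplus\K^m$ define
\[
J(z,h):=z+M^{-1}\sum_{i=1}^mh_ig_i,\qquad
\|(z,h)\|_Z:=\E\|J(z,h)\|.
\]
The vector $J(z,h)$ is distributed as $z+|h|g_1/M$. By convexity and
symmetry,
\begin{equation}\label{eq:sum}
\max\{\|z\|,|h|\}\le\|(z,h)\|_Z\le\|z\|+|h|.
\end{equation}
If $\|(z,h)\|_Z=1$, the function $g\mapsto\|z+|h|g/M\|$ has Euclidean
Lipschitz constant at most $2d/\sqrt n$. With $\eta:=1/(20d)$, Gaussian
concentration gives
\[
\mathbb P\bigl(\bigl|\|J(z,h)\|-1\bigr|>\eta\bigr)
\le2\exp\Bigl(-\frac{n}{3200d^4}\Bigr).
\]
The unit sphere of $Z$ has an $\eta$-net with at most $(60d)^{4m}$
elements, and
\[
\log\bigl(2(60d)^{4m}\bigr)\le20md<\frac{n}{3200d^4}.
\]
Thus some realisation of $J$ satisfies
$|\|J(z,h)\|-1|\le\eta$ on the net, and hence
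$|\|J(z,h)\|-1|\le3\eta$ on the sphere. Consequently, $Z$ is
$(1+1/d)$-isomorphic to a subspace of $X$, and
$\Lambda(Z)\le\lambda':=(1+1/d)\Lambda$.

\smallskip
\emph{Projecting onto a graph.}
Put $\delta:=d_E$ and choose $S\colon E\to\ell_2^m$ with
$\|S\|=\|S^{-1}\|=\sqrt\delta$. There is a projection of norm at most
$\lambda'$ from $Z$ onto the graph of $S$. It has the form
\[
(z,h)\longmapsto\bigl(Uz+Vh,\;S(Uz+Vh)\bigr),
\qquad U+VS=\id_E.
\]
By \eqref{eq:sum}, $|SUz|\le\lambda'\|z\|$ and $\|Vh\|\le\lambda'|h|$.
The Euclidean norm $q(z):=(\delta|SUz|^2+\lambda'^2|Sz|^2)^{1/2}$
therefore satisfies
\[
\|z\|\le\|Uz\|+\|VSz\|\le\sqrt2\,q(z)\le2\lambda'\sqrt\delta\,\|z\|.
\]
Hence $\delta\le2\lambda'\sqrt\delta$. Since $\Lambda\le d$, we obtain
$\delta\le4\Lambda^2(1+3/d)\le4\Lambda^2+12\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
It suffices to prove that
\begin{equation}\label{eq:bootstrap}
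d\le4\Lambda^2+C\Lambda\log(2d).
\end{equation}
Indeed, $\log(2d)\le2\sqrt d$, so \eqref{eq:bootstrap} implies
$d\le C\Lambda^2$. Substituting this into the logarithm gives the
theorem.

Let $y$, $x$, $\Sigma$ and $s_k$ be as in Lemma~\ref{lem:decay}, and
put $r:=\lfloor c_0n/(2d^7)\rfloor$. If $r=0$, then $n<2d^7/c_0$, and
\[
d=\sum_{k=1}^nds_k\le64e\Lambda(1+\log n)\le C\Lambda\log(2d).
\]

Suppose that $r\ge1$. Then $n/r\le4d^7/c_0$, so
$\tau:=\sum_{k>r}s_k$ satisfies
\begin{equation}\label{eq:tail}
d\tau\le64e\Lambda\log(n/r)\le C\Lambda\log(2d).
\end{equation}
Let $m:=\lceil rd^2\rceil\le c_0n/d^5$. Take independent copies
$y_1,\dots,y_m$ of $y$, and set
\[
\widehat\Sigma:=\frac1m\sum_{i=1}^my_i\otimes y_i,\qquad
R:=\widehat\Sigma-\Sigma.
\]
Let $Q$ be the orthogonal projection onto the span of the first $r$
eigenvectors of $\Sigma$, and let $Q':=\id-Q$. In the decomposition
$R=QR+Q'RQ+Q'RQ'$, the first two terms have rank at most $r$. Hence
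\[
\sigma_1(R)\le2\sqrt r\,\sigma_2(R)+\tr(Q'\widehat\Sigma)+\tr(Q'\Sigma).
\]
By \eqref{eq:sampling}, $\E\sigma_1(R)\le2/d+2\tau$. Fix a sample with
$\sigma_1(R)\le2/d+2\tau$, and let $E$ be its span. Apply
Lemma~\ref{lem:moments} to the uniform distribution on the sample and
to $x$, with $\alpha=1$ and $\beta=d$. Together with
Lemma~\ref{lem:small}, this gives
\[
d-1-d\tau\le d_E\le4\Lambda^2+12\Lambda.
\]
Now \eqref{eq:bootstrap} follows from \eqref{eq:tail}.
\end{proof}

\section{A change of Euclidean structure}\label{sec:change}

If $T(F)\subset F$ and $W$ is invertible, then $W(F)$ is invariant
under $WTW^{-1}$. Using the orthogonal projection onto $W(F)$, we get
\begin{equation}\label{eq:similarity}
|\tr(T|_F)|\le\sigma_1(WTW^{-1}).
\end{equation}
We shall bound $\Lambda(X)$ from above by choosing a suitable $W$ for
each $T$.

We use the classical factorisation norm. For a scalar function $\kappa$
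on a product of two sets, $\gamma_2(\kappa)$ is the infimum of
$\sup_u|\alpha(u)|\cdot\sup_v|\beta(v)|$ over all representations
$\kappa(u,v)=\ip{\alpha(u)}{\beta(v)}$ in a Hilbert space. Orthogonal
sums show that $\gamma_2$ is subadditive. If $\kappa$ is supported on
at most $r$ rows, or on at most $r$ columns, then assigning orthonormal
vectors to these gives
\begin{equation}\label{eq:rows}
\gamma_2(\kappa)\le\sqrt r\,\sup|\kappa|.
\end{equation}
From now on, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the usual
coordinate norms.

\begin{lemma}\label{lem:block}
Let $L\ge1$, and let $u_i,v_i\in\K^m$ $(1\le i\le N)$ satisfy
$\|u_i\|_\infty\le m^{-1/2}$ and $\|v_i\|_1\le1$. Put
\[
\theta_i:=\min\bigl\{L,\ \max\{1,m/i\}^{1/8}\bigr\}\qquad(i\ge1).
\]
There is a positive definite operator $W$ on $\K^m$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|Wu_i|\le5/\theta_i$ and $|W^{-1}v_i|\le5/\theta_i$ for
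$1\le i\le N$;
\item $|W^{-1}v|\le5\|v\|_1$ for all $v\in\K^m$;
\item $\sigma_\infty(W^{\pm1})\le5L$ and
$\sigma_4(W^{\pm1})\le8m^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Append the coordinate vectors to the second list, as
$v_{N+1},\dots,v_{N+m}$. Choose an orthonormal basis $f_1,\dots,f_m$
such that $u_i$ and $v_i$, whenever defined, lie in the span of the
$f_b$ with $b\le2i$. Define $\Theta f_b:=\theta_{\lceil b/2\rceil}f_b$.
Then
\begin{equation}\label{eq:Theta}
\id\le\Theta\le L\,\id,\qquad
\tr\Theta^4\le2\sum_{i=1}^m(m/i)^{1/2}\le4m.
\end{equation}
Let $B$ be the Euclidean unit ball, and consider the indexed families
\[
\mathcal U:=(\theta_iu_i)_i\sqcup\Theta^{-1}B,\qquad
\mathcal V:=(\theta_jv_j)_j\sqcup\Theta^{-1}B.
\]
We claim that $\kappa(u,v):=\ip uv$ has $\gamma_2(\kappa)<25$ on
$\mathcal U\times\mathcal V$.

Since $(\theta_i)$ is non-increasing, every member $z$ of either family
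satisfies $|\Theta^{-1}z|\le1$. The identity
$\ip{\Theta^{-1}b}z=\ip b{\Theta^{-1}z}$ shows that the part of
$\kappa$ on $\Theta^{-1}B\times\mathcal V$ has $\gamma_2$-norm at most
one. The same holds for the part on
$(\theta_iu_i)_i\times\Theta^{-1}B$.

There remains the matrix $(\theta_i\theta_j\ip{u_i}{v_j})$. Its part
with $i,j>m$ has $\gamma_2$-norm at most one, since there
$\theta_i=\theta_j=1$. For an integer $s\ge0$, its part with
$2^{-s-1}m<i\le2^{-s}m$ and $j\ge i$ has at most $2^{-s}m$ rows, and
entries bounded by $2^{(s+1)/4}m^{-1/2}$. By \eqref{eq:rows}, this part
has $\gamma_2$-norm at most $2^{(1-s)/4}$. The entries with $j\le m$
and $j<i$ are treated in the same way, using columns. Altogether,
\[
\gamma_2(\kappa)\le3+2\sum_{s=0}^\infty2^{(1-s)/4}<25.
\]

Choose a representation of $\kappa$ with $|\alpha(u)|\le5$ and
$|\beta(v)|\le5$. After an orthogonal projection, we may assume that
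each $\alpha(u)$ lies in the closed span of the $\beta(v)$. Every
linear relation among members of $\mathcal U$ then holds among their
images under $\alpha$. Thus $\alpha$ is induced by a linear map $W_0$
on $\K^m$, and
\[
\ip{W_0z}{\beta(v)}=\ip zv\qquad(z\in\K^m,\ v\in\mathcal V).
\]
In particular, $W_0$ is injective. Put $W:=(W_0^*W_0)^{1/2}$. Then
$|Wu|\le5$ on $\mathcal U$. Also $|\ip zv|\le5|Wz|$ for all $z$, so
$|W^{-1}v|\le5$ on $\mathcal V$. This proves (i), and (ii) follows from
the appended coordinate vectors. Finally,
$\sigma_\infty(W^{\pm1}\Theta^{-1})\le5$, so \eqref{eq:Theta} gives
(iii).
\end{proof}

Now fix integers $L,m_0\ge1$ and put
\[
m_l:=2^lm_0,\qquad H:=\bigoplus_{l=1}^L\ell_2^{m_l},
\]
where the sum is orthogonal. We write $z=(z^l)_{l=1}^L$ for the
components of $z\in H$. The point of the next lemma is that its bound
does not depend on $L$.

\begin{lemma}\label{lem:cancellation}
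Let $u_i,v_i\in H$ $(1\le i\le N)$ satisfy, for every $l$,
\[
\|u_i^l\|_\infty\le m_l^{-1/2},\qquad \|v_i^l\|_1\le1,\qquad
|\ip{u_i^l}{u_j^l}|\le L^{-8}\quad(i\ne j).
\]
Let $W_l$ be given by Lemma~\ref{lem:block} for $(u_i^l)_i$ and
$(v_i^l)_i$, and put $W:=\bigoplus_lW_l$. If
$p_1\ge\dots\ge p_N\ge0$ and $\sum_ip_i\le1$, then
\[
\sigma_1\Bigl(\sum_{i=1}^Np_i\,Wu_i\otimes W^{-1}v_i\Bigr)\le C.
\]
\end{lemma}

\begin{proof}
For $0\le k\le\log_2N$, put
$I_k:=\{i\le N:2^k\le i<2^{k+1}\}$ and $\pi_k:=2^kp_{2^k}$. By
monotonicity,
\[
\sum_k\pi_k\le2,\qquad \sum_{i\in I_k}p_i\le\pi_k,\qquad
\sum_{i\in I_k}p_i^2\le2^{-k}\pi_k^2.
\]
Write $g_i:=Wu_i$ and $h_i:=W^{-1}v_i$. Fix $k$. It is enough to prove
that $Z:=\sum_{i\in I_k}p_i\,g_i\otimes h_i$ satisfies
$\sigma_1(Z)\le C\pi_k$.

Put $t_l:=m_l/2^k$. For $i\in I_k$, Lemma~\ref{lem:block}(i) gives
$|g_i|,|h_i|\le5\sqrt L$ and
\begin{equation}\label{eq:components}
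|g_i^l|,\ |h_i^l|\le10\max\bigl\{L^{-1},\ \max\{1,t_l\}^{-1/8}\bigr\}.
\end{equation}

\smallskip
\emph{The very large blocks.}
The components of $g_i$ with $t_l>L^8$ together have Euclidean norm at
most $10/\sqrt L$, and the same holds for $h_i$. Deleting all these
components changes $Z$ by at most $100\pi_k$ in the norm $\sigma_1$. It
remains to sum, over $l,l'$ with $t_l,t_{l'}\le L^8$, the trace norms
of
\[
Z_{ll'}:=\sum_{i\in I_k}p_i\,g_i^l\otimes h_i^{l'}.
\]
For these blocks, \eqref{eq:components} gives
\begin{equation}\label{eq:first}
\sigma_1(Z_{ll'})\le
100\pi_k\bigl(\max\{1,t_l\}\max\{1,t_{l'}\}\bigr)^{-1/8}.
\end{equation}

\smallskip
\emph{Cancellation in the small blocks.}
We have $Z_{ll'}=W_lMW_{l'}^{-1}$, where
$M:=\sum_{i\in I_k}p_i\,u_i^l\otimes v_i^{l'}$. The $b$-th column of
$M$ is $\sum_{i\in I_k}c_{ib}u_i^l$, where
$c_{ib}:=p_i\overline{v_i^{l'}(b)}$. Its squared length is at most
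\[
\sum_{i\in I_k}|c_{ib}|^2+L^{-8}\Bigl(\sum_{i\in I_k}|c_{ib}|\Bigr)^2.
\]
Write $M=M'+M''$, where $M'$ keeps the columns for which the first term
is at least the second, and $M''$ keeps the others. Since
$\sum_{i,b}|c_{ib}|^2\le2^{-k}\pi_k^2$ and
$\sum_{i,b}|c_{ib}|\le\pi_k$, we obtain
\[
\sigma_2(M')\le\sqrt2\,2^{-k/2}\pi_k,\qquad
\sigma_1(M'')\le\sqrt2\,L^{-4}\pi_k.
\]
H\"older's inequality for Schatten norms and
Lemma~\ref{lem:block}(iii) now give
\begin{equation}\label{eq:second}
\begin{split}
\sigma_1(Z_{ll'})
&\le\sigma_4(W_l)\,\sigma_2(M')\,\sigma_4(W_{l'}^{-1})
+25L^2\sigma_1(M'')\\
&\le100\pi_k(t_lt_{l'})^{1/4}+36L^{-2}\pi_k.
\end{split}
\end{equation}

\smallskip
\emph{Summation.}
Use $\min\{\alpha+\beta,\gamma\}\le\beta+\alpha^{1/5}\gamma^{4/5}$,
where $\alpha+\beta$ is the bound in \eqref{eq:second} and $\gamma$ is
the bound in \eqref{eq:first}. With
$\varphi(t):=\min\{t,t^{-1}\}^{1/20}$, this gives
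\[
\sigma_1(Z_{ll'})\le36L^{-2}\pi_k+100\pi_k\,\varphi(t_l)\varphi(t_{l'}).
\]
There are at most $L^2$ pairs $(l,l')$, and $\sum_l\varphi(t_l)\le C$
because $t_{l+1}=2t_l$. Hence $\sigma_1(Z)\le C\pi_k$.
\end{proof}

\section{The extremal spaces: proof of Theorem~B}\label{sec:B}

\begin{theorem}\label{thm:example}
There is an absolute constant $C_1\ge1$ with the following property.
For every integer $L\ge1$ and every $a\ge L^3$, there is a normed space
$X$ such that
\[
\dim X\le C_1a^24^L,\qquad \Lambda(X)\le C_1a,\qquad d_X\ge aL/2.
\]
\end{theorem}

\begin{proof}
Let $m_0:=\lceil C_0a^22^L\rceil$, where $C_0\ge9$ is an absolute
constant fixed below. Let $H$ be as in Section~\ref{sec:change}, and
put
\[
n_0:=\dim H\le2^{L+1}m_0\le4C_0a^24^L,\qquad N:=16n_0,\qquad
A:=\sqrt{aL}.
\]

\smallskip
\noindent\emph{Choosing the vertices.}
Take independent, uniformly distributed vectors
$u_i^l\in\{\pm m_l^{-1/2}\}^{m_l}$ for $i\le N$ and $l\le L$. The
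vectors $y_i:=L^{-1/2}u_i\in H$ have Euclidean norm one and second
moment
\[
\Sigma:=\bigoplus_{l=1}^L\frac1{Lm_l}\,\id_{\ell_2^{m_l}}.
\]
We claim that some choice satisfies
\begin{equation}\label{eq:choice}
\sigma_1\Bigl(\frac1N\sum_{i=1}^Ny_i\otimes y_i-\Sigma\Bigr)\le1,
\qquad
|\ip{u_i^l}{u_j^l}|\le L^{-8}\quad(i\ne j,\ 1\le l\le L).
\end{equation}
By \eqref{eq:sampling}, the trace norm in \eqref{eq:choice} has
expectation at most $\sqrt{n_0/N}=1/4$. The first condition therefore
fails with probability at most $1/4$. By Hoeffding's inequality, the
second fails with probability at most
$LN^2\exp(-m_0/(2L^{16}))$. Since $L\le\log_2m_0$, $N\le32m_0^2$ and
$m_0\ge C_0$, this is less than $1/2$ once $C_0$ is large enough. We
fix such a $C_0$ and vectors satisfying \eqref{eq:choice}.

\smallskip
\noindent\emph{Defining the norm.}
Let $B$ be the Euclidean unit ball of $H$, and put
\[
\mathcal Q:=\{\xi\in H:\|\xi^l\|_1\le L^{-1/2}\text{ for all }l\}.
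\]
The polar of $A\mathcal Q$ is
$(A\mathcal Q)^\circ=\{z:AL^{-1/2}\sum_l\|z^l\|_\infty\le1\}$. Let $X$
be $H$ with the norm whose unit ball is
\[
K:=\aconv\bigl(B\cup\{Ay_1,\dots,Ay_N\}\bigr)\cap(A\mathcal Q)^\circ,
\]
where $\aconv$ denotes the absolutely convex hull. Since
$B\cap(A\mathcal Q)^\circ\subset K\subset(A\mathcal Q)^\circ$, the dual
ball satisfies
\begin{equation}\label{eq:dualball}
A\mathcal Q\subset K^\circ\subset\conv(B\cup A\mathcal Q).
\end{equation}

\smallskip
\noindent\emph{Estimating $d_X$.}
Each $Ay_i$ belongs to $K$, because
\[
AL^{-1/2}\sum_{l=1}^L\|Ay_i^l\|_\infty
=a\sum_{l=1}^Lm_l^{-1/2}\le3a\,m_0^{-1/2}\le1.
\]
Let $x$ be a random vector with independent components, each $x^l$
being uniformly distributed over the signed coordinate vectors of
$\ell_2^{m_l}$ multiplied by $L^{-1/2}$. Then $|x|=1$,
$\Sigma_x=\Sigma$ and $x\in\mathcal Q$. In particular,
$\|x\|_*\le1/A$. Apply Lemma~\ref{lem:moments} to the uniform
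distribution on $y_1,\dots,y_N$ and to $x$. By \eqref{eq:choice},
\[
d_X\ge A^2/2=aL/2.
\]

\smallskip
\noindent\emph{Estimating $\Lambda(X)$.}
Let $\nu(T)\le1$. By the definition of $K$ and \eqref{eq:dualball}, $T$
is a convex combination of operators of the four forms
\[
A^2y_i\otimes\xi,\qquad Ay_i\otimes b,\qquad Ab\otimes\xi,\qquad
b\otimes b'\qquad(\xi\in\mathcal Q,\ b,b'\in B).
\]
Collect the terms of the first form with the same index $i$. As
$\mathcal Q$ is convex and $A^2/L=a$, we get
\[
T=a\sum_{i=1}^Np_i\,u_i\otimes v_i+R,
\qquad p_i\ge0,\quad\sum_ip_i\le1,\quad\|v_i^l\|_1\le1,
\]
where $R$ lies in the convex hull of the operators of the other three
forms. Relabel the indices so that $(p_i)$ is non-increasing; this does
not affect \eqref{eq:choice}. Let $W$ be the operator of
Lemma~\ref{lem:cancellation}.

By Lemma~\ref{lem:block}, we have $|Wy_i|\le5$ for all $i$,
$|W^{-1}\xi|\le5$ for all $\xi\in\mathcal Q$, and
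$\sigma_\infty(W^{\pm1})\le5L$. Since $a\ge L^3$,
\[
\sigma_1(WRW^{-1})\le25\max\{AL,L^2\}\le25a.
\]
Lemma~\ref{lem:cancellation} then gives $\sigma_1(WTW^{-1})\le Ca$. By
\eqref{eq:similarity} and Lemma~\ref{lem:duality}, $\Lambda(X)\le Ca$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
\emph{Upper bound.}
Suppose that $\dim X\le n$ and $\Lambda(X)\le\lambda$. Summing the
estimate of Lemma~\ref{lem:decay} gives
\[
d_X\le\sum_{k\le\lambda^2}\frac e{\sqrt k}
+\sum_{\lambda^2<k\le n}\frac{64e\lambda}k
\le2e\lambda+64e\lambda\Bigl(1+\log\frac n{\lambda^2}\Bigr)
\le180\,\lambda\log\frac{en}{\lambda^2}.
\]

\smallskip
\emph{Lower bound.}
If $\lambda<2C_1$, the assertion follows from $\Delta(n,\lambda)\ge1$
by taking $c$ small. Otherwise, put
\[
a:=\frac{\lambda}{2C_1},\qquad
L:=\Bigl\lfloor\min\Bigl\{a^{1/3},\ 1+\log_4\frac n{\lambda^2}\Bigr\}
\Bigr\rfloor\ge1.
\]
The space $X$ of Theorem~\ref{thm:example} satisfies
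$\Lambda(X)\le\lambda$ and $\dim X\le4C_1a^2n/\lambda^2\le n$. Hence
\[
\Delta(n,\lambda)\ge\frac{aL}2
\ge c\lambda\min\Bigl\{\lambda^{1/3},\,\log\frac{en}{\lambda^2}\Bigr\}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Corollary]
If $\dim X\le n$, then $1\le\Lambda(X)\le\sqrt n$, and Theorem~B gives
$d_X\le180\Lambda(X)\log(en)$. For the converse, take
$\lambda:=n^{1/4}$. Both $\lambda^{1/3}$ and $\log(en/\lambda^2)$ are
at least $c\log(en)$. Theorem~B therefore provides a space of dimension
at most $n$ with $\Lambda(X)\le\lambda$ and $d_X\ge c\lambda\log(en)$.
\end{proof}

\begin{remark}
The hypothesis $a\ge L^3$ in Theorem~\ref{thm:example} is needed only
to estimate the remainder $R$. It is the source of the term
$\lambda^{1/3}$ in Theorem~B, and we do not claim that this exponent is
optimal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ader}
O.~B. Ader, An affine invariant of convex regions,
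\emph{Duke Math. J.} \textbf{4} (1938), 291--299.

\bibitem{AK}
F.~Albiac and N.~J. Kalton, \emph{Topics in Banach Space Theory},
Graduate Texts in Mathematics 233, Springer, New York, 2006.

\bibitem{Basso}
G.~Basso, Almost minimal orthogonal projections, arXiv:2001.08698.

\bibitem{FLM}
T.~Figiel, J.~Lindenstrauss and V.~D. Milman, The dimension of almost
spherical sections of convex bodies, \emph{Acta Math.} \textbf{139}
(1977), 53--94.

\bibitem{Gluskin}
E.~D. Gluskin, Diameter of the Minkowski compactum is approximately
equal to $n$, \emph{Funct. Anal. Appl.} \textbf{15} (1981), 57--58.

\bibitem{GK}
F.~Grundbacher and T.~Kobos, On certain extremal Banach--Mazur
distances and Ader's characterization of distance ellipsoids,
arXiv:2407.08829.

\bibitem{JKMR}
W.~B. Johnson, H.~K\"onig, B.~Maurey and J.~R. Retherford, Eigenvalues
of $p$-summing and $\ell_p$-type operators in Banach spaces,
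\emph{J. Funct. Anal.} \textbf{32} (1979), 353--380.

\bibitem{KM}
M.~I. Kadets and B.~S. Mityagin, Complemented subspaces in Banach
spaces, \emph{Russian Math. Surveys} \textbf{28} (1973), no.~6, 77--95.

\bibitem{Kalton}
N.~J. Kalton, The complemented subspace problem revisited,
\emph{Studia Math.} \textbf{188} (2008), 223--257.

\bibitem{LT}
J.~Lindenstrauss and L.~Tzafriri, On the complemented subspaces
problem, \emph{Israel J. Math.} \textbf{9} (1971), 263--269.

\bibitem{Milman}
V.~D. Milman, A new proof of A.~Dvoretzky's theorem on cross-sections
of convex bodies, \emph{Funkcional. Anal. i Prilo\v zen.} \textbf{5}
(1971), no.~4, 28--37.

\bibitem{Pisier}
G.~Pisier, Weak Hilbert spaces, \emph{Proc. London Math. Soc.} (3)
\textbf{56} (1988), 547--579.

\bibitem{PS}
R.~T. Powers and E.~St{\o}rmer, Free states of the canonical
anticommutation relations, \emph{Comm. Math. Phys.} \textbf{16} (1970),
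1--33.

\bibitem{TJ}
N.~Tomczak-Jaegermann, \emph{Banach--Mazur Distances and
Finite-Dimensional Operator Ideals}, Longman, Harlow, 1989.

\end{thebibliography}

\end{document}
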